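\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\epsi}{\varepsilon}

\begin{document}

\title[Subelliptic Dirichlet problems]{On the $W^{2,p}$ regularity for subelliptic Dirichlet problems with characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35H20; Secondary 35B65, 35J25, 35R03}

\begin{abstract}
We prove global second-order estimates for the Dirichlet problem associated with H\"ormander vector fields of any step, on any bounded smooth domain. Nothing is assumed at the characteristic points. For a source in $L^q$, the second horizontal derivatives belong to $L^p$ up to the boundary whenever $p<2q/(q+1)$. For bounded data this gives every $p<2$, and the horizontal gradient belongs to $L^\beta$ for every $\beta<4$. Examples on Carnot groups show that these are the best thresholds that hold in all steps.
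\end{abstract}

\maketitle

\section{Introduction}

Let $X=(X_1,\dots,X_m)$ be smooth real vector fields defined near the closure of a bounded $C^\infty$ domain $\Omega\subset\bR^n$. We assume H\"ormander's condition: the fields and their commutators of length at most $r$ span $\bR^n$ at each point of $\overline\Omega$. The least such $r$ is the \emph{step}. This paper concerns the Dirichlet problem
\begin{equation}
 \left\{
 \begin{aligned}
  Lu:=\sum_{j=1}^m X_j^*X_ju&=f &&\text{in }\Omega,\\
  u&=0 &&\text{on }\p\Omega,
 \end{aligned}
 \right.
 \tag{P}\label{prob}
\end{equation}
where $X_j^*=-X_j-\operatorname{div}X_j$. We write $Xu=(X_ju)_j$ and $X^2u=(X_iX_ju)_{i,j}$, and denote the corresponding Sobolev spaces by $W^{k,p}_X$. A boundary point is \emph{characteristic} if every $X_j$ is tangent to $\p\Omega$ there.

By the theorem of Rothschild and Stein \cite{RS}, $f\in L^q$ implies $X^2u\in L^q_{\rm loc}(\Omega)$ for $1<q<\infty$. We ask what remains of this at the boundary:
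\begin{center}
\textit{given $f\in L^q(\Omega)$, for which $p$ must $X^2u$ belong to $L^p(\Omega)$,\\ whatever the vector fields and the domain?}
\end{center}

Characteristic points often cannot be avoided. For instance, every smooth embedded sphere in the first Heisenberg group has one. Near such a point, $Xu$ may be unbounded although all the data are smooth \cite{Jerison2}. In step three and higher, a smooth boundary may even have cusps and spines in the geometry of the vector fields.

Our first theorem holds without any geometric hypothesis. Fix a smooth function $\rho$ with $\Omega=\{\rho>0\}$ and $\nabla\rho\neq0$ on $\{\rho=0\}$. In $\Omega$, it is comparable to the Euclidean distance to $\p\Omega$. By \emph{the solution} of \eqref{prob} we mean the variational solution if $f\in L^2$, and its extension by continuity if $f\in L^1$; see Section~\ref{sec-spaces}.

\begin{theorem}\label{thm-main}
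Let $X$ satisfy H\"ormander's condition, let $\Omega$ be a bounded $C^\infty$ domain, and let $u$ be the solution of \eqref{prob}.
\begin{enumerate}
\item If $f\in L^\infty(\Omega)$, then for $0<\epsi\leq1/2$,
\begin{equation}\label{eq-main-weighted}
 \int_\Omega\bigl(\rho^{\epsi}|X^2u|^2+\rho^{\epsi-1}|Xu|^2\bigr)\,dx
 \leq\frac C\epsi\|f\|_{L^\infty(\Omega)}^2,
\end{equation}
where $C=C(X,\rho)$.
\item If $1<q\leq\infty$, $f\in L^q(\Omega)$, and
\[
 1\leq p<\frac{2q}{q+1}\qquad(1\leq p<2\text{ if }q=\infty),
\]
then $u\in W^{2,p}_X(\Omega)\cap W^{1,p}_{X,0}(\Omega)$ and
\begin{equation}\label{eq-main}
 \|u\|_{W^{2,p}_X(\Omega)}\leq C\|f\|_{L^q(\Omega)},
\end{equation}
where $C=C(X,\Omega,p,q)$.
\end{enumerate}
\end{theorem}

The theorem covers all sub-Laplacians on Carnot groups. It also covers $\sum X_i^*a_{ij}X_j$ for a smooth, symmetric, positive definite matrix $a$, since $X$ may be replaced by $a^{1/2}X$. For nonzero boundary values we have the following consequence.

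\begin{corollary}\label{cor-data}
Let $X$ and $\Omega$ be as in Theorem~\ref{thm-main}, and let $f\in L^\infty(\Omega)$ and $\varphi\in C^2(\overline\Omega)$. Suppose that $Lu=f$ in $\Omega$ and $u-\varphi\in W^{1,2}_{X,0}(\Omega)$. Then, for $1\leq p<2$ and $1\leq\beta<4$,
\[
 \|X^2u\|_{L^p(\Omega)}+\|Xu\|_{L^\beta(\Omega)}
 \leq C\bigl(\|f\|_{L^\infty(\Omega)}+\|\varphi\|_{C^2(\overline\Omega)}\bigr).
\]
\end{corollary}

Our second theorem shows that the loss of integrability in \eqref{eq-main} does occur.

\begin{theorem}\label{thm-sharp}
For each $r\geq3$, there are a sub-Laplacian on a Carnot group of step $r$ and a bounded $C^\infty$ domain $\Omega$ with the following properties. Let $p,q,\beta\in[1,\infty]$.
\begin{enumerate}
\item If $\|X^2u\|_{L^p(\Omega)}\leq C\|f\|_{L^q(\Omega)}$ for all solutions of \eqref{prob} with bounded $f$, then
\begin{equation}\label{eq-necessary}
 \frac2p\geq1+\frac1q-\frac2r\Bigl(1-\frac1q\Bigr).
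\end{equation}
\item If $\|Xu\|_{L^\beta(\Omega)}\leq C\|f\|_{L^\infty(\Omega)}$ for all such solutions, then $1/\beta\geq1/4-1/r$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $p>2q/(q+1)$, then \eqref{eq-necessary} fails for large $r$. By the closed graph theorem, some $f\in L^q(\Omega)$ then has $X^2u\notin L^p(\Omega)$. The two theorems therefore answer the question above for every $p\neq2q/(q+1)$. We do not decide the borderline case. Similarly, the number $4$ in Corollary~\ref{cor-data} cannot be increased. Note also that \eqref{eq-necessary} excludes $p=q>1$ for every $r\geq3$.
\end{remark}

The boundary theory for these operators begins with Kohn and Nirenberg \cite{KN} and Derridj \cite{Derridj}, who proved that solutions with smooth data are smooth near non-characteristic points. On the Heisenberg group, Jerison obtained sharp Schauder estimates at such points \cite{Jerison1}. He also analyzed a class of isolated characteristic points, where the regularity turns out to depend on the second-order shape of the boundary \cite{Jerison2}. The non-characteristic Schauder theory was extended to Carnot groups by Baldi, Citti, and Cupini \cite{BCC} and by Banerjee, Garofalo, and Munive \cite{BGM}. For general H\"ormander fields, Street has recently proved a priori estimates and higher-order Gaussian bounds for a large class of boundary value problems \cite{Street1,Street2}. These results, too, are stated near non-characteristic points.

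Estimates that include the characteristic set have mostly concerned $u$ and $Xu$, under assumptions on the complement of $\Omega$. Danielli \cite{Danielli} proved boundary continuity estimates under a capacity condition. Lanconelli and Uguzzoni \cite{LU} and Capogna, Garofalo, and Nhieu \cite{CGN} bounded the horizontal gradient of the Green function under an exterior ball condition in the intrinsic geometry. Smoothness of $\p\Omega$ implies neither condition. We know of no earlier result that gives even $X^2u\in L^1(\Omega)$ for smooth data on an arbitrary smooth domain in arbitrary step.

\medskip

The proof of Theorem~\ref{thm-main} has three parts. First, the boundary is uniformly non-characteristic below the scale
\[
 \delta:=|X\rho|+|\rho|^{1/2}.
\]
This allows us to bound $X^2u$ by $\delta^{-1}Xu$. A Whitney-type reduction of this form is used by Khandelwal and Li \cite[Proposition~3.1]{KL} for the mixed problem for the Laplacian, with $\delta$ the distance to the interface. Second, and this is the main step, we prove that
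\[
 \int_{\{0<\rho<s\}}|Xu|^2\,dx\leq Cs\|f\|_{L^\infty(\Omega)}^2 .
\]
The layer here is Euclidean, which is why the step does not appear in the exponents. The idea is to freeze the noise in the diffusion generated by $-L$. The minimum of $\rho$ along a trajectory is then a semiconcave function of the starting point, and the set where it lies in $(0,s]$ has volume $O(s)$. Third, we prove an estimate for data near $L^1$ by extending $u$ by zero, and we interpolate.

Section~\ref{sec-prelim} collects the function spaces and the interior theory. The reduction is carried out in Section~\ref{sec-whitney}. Sections~\ref{sec-bounded} and~\ref{sec-L1} contain the estimates for bounded data and for data near $L^1$, which are combined in Section~\ref{sec-interpolation}. The examples are given in Section~\ref{sec-examples}.

\section{Function spaces and interior estimates}\label{sec-prelim}

It is convenient to work on a torus. Choose a cutoff $\chi$ that equals $1$ near $\overline\Omega$ and is supported where H\"ormander's condition holds. Replace $X$ by the system consisting of the fields $\chi X_j$ and $(1-\chi)\p_i$, and extend it periodically from a large cube. We obtain a H\"ormander system on a flat torus $\bT\supset\overline\Omega$, and nothing has changed near $\overline\Omega$. We keep the notation $X$ and $L$, and we take $\rho\in C^\infty(\bT)$. Constants may depend on $X$ and $\rho$ throughout.

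\subsection{Function spaces and the solution operator}\label{sec-spaces}

For a word $I=(i_1,\dots,i_k)$, put $X^I=X_{i_1}\cdots X_{i_k}$ and $|I|=k$. For an open set $D$, the space $W^{k,p}_X(D)$ consists of those $v$ whose distributional derivatives $X^Iv$, $|I|\leq k$, are in $L^p(D)$. The closure of $C_c^\infty(D)$ in $W^{1,p}_X(D)$ is denoted by $W^{1,p}_{X,0}(D)$. Its elements are always extended by zero, and then belong to $W^{1,p}_X(\bT)$. Smooth functions are dense in $W^{1,p}_X$ for $p<\infty$, and the usual chain and truncation rules hold; see \cite{GN}.

\begin{definition}
A family of systems of vector fields on a fixed open set is \emph{uniform} if the coefficients are bounded in $C^k$ for every $k$, and there are $r$ and $c>0$ such that, for each system and at each point, some $n$ commutators of length at most $r$ have determinant at least $c$ in absolute value.
\end{definition}

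For $Y$ in a uniform family and $v$ supported in a fixed compact set, one has the subelliptic estimate
\begin{equation}\label{eq-subelliptic}
 \|v\|_{H^\gamma}\leq C\bigl(\|Yv\|_{L^2}+\|v\|_{L^2}\bigr),
\end{equation}
where $\gamma\in(0,1]$ and $C$ do not depend on $Y$; see \cite{Hormander,Kohn} and \cite[Chapter~8]{StreetBook}.

In particular, $W^{1,2}_X(\bT)$ embeds compactly in $L^{b}(\bT)$ for some $b>2$. A function with $Xv=0$ on $\bT$ is constant. Hence $\|v\|_{L^b}\leq C\|Xv\|_{L^2}$ on $W^{1,2}_{X,0}(\Omega)$. For $f\in L^2(\Omega)$, there is therefore a unique $u=Gf\in W^{1,2}_{X,0}(\Omega)$ with
\[
 \int_\Omega Xu\cdot X\phi\,dx=\int_\Omega f\phi\,dx
 \qquad\text{for all }\phi\in W^{1,2}_{X,0}(\Omega).
\]
The operator $G$ is symmetric and preserves positivity. Stampacchia's truncation argument shows that it is bounded on $L^\infty(\Omega)$. By duality and interpolation, it extends to $L^1(\Omega)$ and
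\begin{equation}\label{eq-G}
 \|Gf\|_{L^q(\Omega)}\leq C\|f\|_{L^q(\Omega)},\qquad1\leq q\leq\infty.
\end{equation}
We call $Gf$ the solution of \eqref{prob}.

\subsection{Control balls and interior estimates}

Let $d(x,y)$ be the least time needed to join $x$ to $y$ by a curve with velocity $\sum a_j(t)X_j$, $|a(t)|\leq1$. Write $B(x,s)$ for the open balls of $d$, and $\bB_t$ for the Euclidean ball of radius $t$ about the origin. We use four known results. They hold with some $s_*>0$ and $\theta\in(0,1)$.

\smallskip
\noindent\textbf{(F1) Doubling and scaling} (\cite{NSW}; see also \cite[Section~3.3]{StreetBook}). One has $|B(x,2s)|\leq C|B(x,s)|$. For $x\in\bT$ and $s\leq s_*$, there is a diffeomorphism $\Phi=\Phi_{x,s}$ of $\bB_1$ onto an open set such that
\[
 \Phi(0)=x,\qquad B(x,\theta s)\subset\Phi(\bB_{1/2}),\qquad\Phi(\bB_1)\subset B(x,s).
\]
The pulled-back systems $\Phi^*(sX)$ form a uniform family. The functions $|\det D\Phi|/|B(x,s)|$ are bounded in every $C^k$ and bounded away from zero, uniformly in $x$ and $s$.

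\smallskip
\noindent\textbf{(F2) Poincar\'e inequality} (\cite{JerisonP}). For $B=B(x,s)$, $s\leq s_*$, and $v\in W^{1,2}_X(\bT)$,
\[
 \|v-v_B\|_{L^2(B)}\leq Cs\|Xv\|_{L^2(B)},\qquad v_B:=\fint_Bv.
\]

\smallskip
\noindent\textbf{(F3) $L^q$ estimates} (\cite{RS}). If $1<q<\infty$ and $v,Lv\in L^q(\bT)$, then
\[
 \|v\|_{W^{2,q}_X(\bT)}\leq C_q\bigl(\|Lv\|_{L^q(\bT)}+\|v\|_{L^q(\bT)}\bigr).
\]

\smallskip
\noindent\textbf{(F4) Gaussian bounds} (\cite{JSC}). For $0<t\leq1$, the kernel $h_t$ of $e^{-tL}$ on $\bT$ satisfies
\[
 |X_x^Ih_t(x,y)|\leq\frac{C_I\,t^{-|I|/2}}{|B(x,\sqrt t)|}\exp\Bigl(-\frac{d(x,y)^2}{C_It}\Bigr).
\]

We record three consequences. If $v$ vanishes on a fixed fraction of $B=B(x,s)$, then (F2) gives
\begin{equation}\label{eq-poincare-zero}
 \|v\|_{L^2(B)}\leq Cs\|Xv\|_{L^2(B)}.
\end{equation}
By (F1), a fixed fraction of $B(x,s/\theta)$ lies outside $B(x,s)$. Thus
\begin{equation}\label{eq-friedrichs}
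 \|v\|_{L^2}\leq Cs\|Xv\|_{L^2}\qquad\text{for }v\in W^{1,2}_{X,0}(B(x,s)),\quad s\leq\theta s_*.
\end{equation}
Finally, (F1) provides a cutoff $\zeta$ supported in $B=B(x,s)$, equal to $1$ on $B(x,\theta s)$, with $|X^I\zeta|\leq C_Is^{-|I|}$. If $v\in W^{1,2}_X(\bT)$ and $Lv=f$ in $B$, we apply (F3) to $\zeta(v-v_B)$ and use (F2) to get
\begin{equation}\label{eq-interior}
 \fint_{B(x,\theta s)}|X^2v|^2\leq C\fint_{B(x,s)}\bigl(|f|^2+s^{-2}|Xv|^2\bigr).
\end{equation}

\section{A Whitney-type reduction}\label{sec-whitney}

In this section we bound the second derivatives by a weighted norm of the first. Recall that $\delta=|X\rho|+|\rho|^{1/2}$. This function vanishes exactly on the characteristic set.

\begin{proposition}\label{prop-whitney}
Let $f\in L^\infty(\Omega)$ and $u=Gf$. For $0\leq\epsi\leq1$,
\[
 \int_\Omega\rho^\epsi|X^2u|^2\,dx\leq C\|f\|_{L^\infty(\Omega)}^2+C\int_\Omega\delta^{2\epsi-2}|Xu|^2\,dx,
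\]
where $C$ does not depend on $\epsi$.
\end{proposition}

Since $X^2\rho$ is bounded, integration along curves gives, for $y\in B(x,s)$,
\begin{equation}\label{eq-taylor}
 |X\rho(y)-X\rho(x)|\leq Cs,\qquad|\rho(y)-\rho(x)|\leq s|X\rho(x)|+Cs^2.
\end{equation}

\subsection{Estimate at non-characteristic scales}

We need the estimate of Kohn and Nirenberg with a constant that is uniform over a family of operators, so we recall its proof. Let $Q=(-1,1)^n$ and, for $t>0$, let $Q^t=Q\cap\{y_n>-t\}$.

\begin{lemma}\label{lem-unit}
Let $Y$ belong to a uniform family on $Q$ for which $\sum_j(Y_jy_n)^2\geq c>0$. Suppose that $v\in L^2(Q^t)$, that $\zeta v\in W^{1,2}_{Y,0}(Q^t)$ for all $\zeta\in C_c^\infty(Q)$, and that $\sum Y_j^*Y_jv=0$ in $Q^t$. Then
\[
 \sum_{|\alpha|\leq2}|\p^\alpha v(0)|\leq C\|v\|_{L^2(Q^t)},
\]
where $C$ does not depend on $Y$ or $t$.
\end{lemma}

\begin{proof}
By \cite{Hormander,KN,Derridj}, $v$ is smooth in $Q\cap\{y_n\geq-t\}$ and vanishes on $Q\cap\{y_n=-t\}$. Let $\Lambda=(1-\p_1^2-\dots-\p_{n-1}^2)^{1/2}$ and $\|w\|_\sigma=\|\Lambda^\sigma w\|_{L^2(\{y_n>-t\})}$. With $\gamma$ from \eqref{eq-subelliptic}, put
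\[
 N_\sigma(\zeta):=\|\zeta v\|_{\sigma+\gamma}+\|\zeta Yv\|_\sigma,\qquad\zeta\in C_c^\infty(Q).
\]
Caccioppoli's inequality and \eqref{eq-subelliptic}, applied to the zero extension of $\zeta v$, give $N_0(\zeta)\leq C\|v\|_{L^2(Q^t)}$. We claim that, for $\sigma\geq\gamma/2$ and $\zeta'=1$ near $\operatorname{supp}\zeta$,
\begin{equation}\label{eq-induction}
 N_\sigma(\zeta)\leq CN_{\sigma-\gamma/2}(\zeta').
\end{equation}

Because $\sum(Y_jy_n)^2\geq c$, the field $\p_n$ is a smooth combination of the $Y_k$ and of $\p_1,\dots,\p_{n-1}$. Consequently, if $P$ is $\Lambda^a$ with a cutoff on each side, then
\begin{equation}\label{eq-commutator}
 [Y_j,P]=A_j+\sum_kB_{jk}Y_k.
\end{equation}
Here $A_j$ and $B_{jk}$ are tangential pseudodifferential operators of orders $a$ and $a-1$, with uniform bounds and the same support properties as $P$. Test the equation with $Pv$, where $P=\zeta\Lambda^{2\sigma}\zeta$. This yields
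\begin{align*}
 \|\zeta Yv\|_\sigma^2&=-\sum_j\langle Y_jv,[Y_j,P]v\rangle\\
 &\leq C\|\zeta'Yv\|_{\sigma-\gamma/2}\bigl(\|\zeta'v\|_{\sigma+\gamma/2}+\|\zeta'Yv\|_{\sigma-1+\gamma/2}\bigr)
 \leq CN_{\sigma-\gamma/2}(\zeta')^2.
\end{align*}
Next apply \eqref{eq-subelliptic} to the zero extension of $\zeta'\Lambda^\sigma\zeta v$. Using \eqref{eq-commutator} and the fact that $(1-\zeta')\Lambda^\sigma\zeta$ is tangentially smoothing, we obtain
\[
 \|\zeta v\|_{\sigma+\gamma}\leq C\bigl(\|\zeta Yv\|_\sigma+\|\zeta'v\|_\sigma+\|\zeta'Yv\|_{\sigma-1}\bigr).
\]
This proves \eqref{eq-induction}.

By iteration, each tangential derivative of $v$ and of $Yv$, and hence of $\p_nv$, is bounded in $L^2(Q^t\cap\frac12Q)$ by $C\|v\|_{L^2(Q^t)}$. The coefficient of $-\p_n^2v$ in the equation is $\sum(Y_jy_n)^2$. Solving for $\p_n^2v$ and differentiating, we get the same bound for every derivative of $v$. The Sobolev embedding on $\frac12Q\cap\{y_n>0\}$ completes the proof.
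\end{proof}

\begin{lemma}\label{lem-harmonic}
There is $c_1>0$ with the following property. Let $x\in\Omega$ and $0<s\leq c_1|X\rho(x)|$. If $v\in W^{1,2}_{X,0}(\Omega)$ and $Lv=0$ in $B(x,s)\cap\Omega$, then
\[
 |X^2v(x)|\leq Cs^{-2}\Bigl(\fint_{B(x,s)}v^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $c_1$ so small that $s\leq s_*$. Let $\Phi=\Phi_{x,s}$, $Y=\Phi^*(sX)$, and
\[
 \widetilde\rho:=\frac{\rho\circ\Phi-\rho(x)}{s|X\rho(x)|}.
\]
If $c_1$ is small, \eqref{eq-taylor} gives $1/2\leq|Y\widetilde\rho|\leq2$ on $\bB_1$. For $|I|\geq2$,
\[
 |Y^I\widetilde\rho|\leq\frac{C_Is^{|I|-1}}{|X\rho(x)|}\leq C_I.
\]
By uniformity, each $\p_i$ is a combination of commutators of the $Y_j$ with coefficients bounded in every $C^k$. Thus $\widetilde\rho$ is bounded in every $C^k$, and $|\nabla\widetilde\rho|\geq c$.

We may therefore take $\widetilde\rho$ as the last coordinate on a neighborhood of $0$ of fixed size, and then dilate by a fixed factor so that the coordinates range over $Q$. The domain becomes $Q^t$ for some $t>0$. The equation becomes $\sum Y_j^*(JY_jv)=0$, where the normalized Jacobian $J$ is bounded in every $C^k$ and bounded away from zero. Lemma~\ref{lem-unit} applies to the fields $J^{1/2}Y_j$. Changing variables back gives the result.
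\end{proof}

\subsection{Proof of Proposition~\ref{prop-whitney}}

We use a second scale,
\[
 \ell:=\rho/\delta\leq\delta\qquad\text{in }\Omega.
\]
By \eqref{eq-taylor}, there is a small $c_0>0$ such that, for every $x\in\Omega$,
\begin{equation}\label{eq-slow}
\begin{aligned}
 &\tfrac12\delta(x)\leq\delta\leq2\delta(x),\quad|X\rho-X\rho(x)|\leq\tfrac14\delta(x)&&\text{on }B(x,c_0\delta(x)),\\
 &\tfrac12\rho(x)\leq\rho\leq2\rho(x)&&\text{on }B(x,c_0\ell(x)).
\end{aligned}
\end{equation}
In particular, $B(x,c_0\ell(x))\subset\Omega$, and $\ell\simeq\ell(x)$ on this ball. We also require $c_0\leq\min\{1,c_1/2\}$ and $c_0\sup\delta\leq\theta s_*$. Put $c_2=\theta c_0/4$, and normalize $\|f\|_{L^\infty}=1$. We claim that, for each $x\in\Omega$, with $\delta=\delta(x)$ and $\ell=\ell(x)$,
\begin{equation}\label{eq-local}
 \fint_{B(x,c_2\ell)}|X^2u|^2\leq C\log^2\frac{2\delta}{\ell}+\frac C{\delta^2}\fint_{B(x,c_0\delta)}|Xu|^2.
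\end{equation}

If $\ell\geq c_0\delta/16$, this follows from doubling and from \eqref{eq-interior} on $B(x,c_0\ell)$. In Steps 1 and 2 we assume that $\ell<c_0\delta/16$. Then $\rho(x)<c_0\delta^2/16$, so $|X\rho(x)|\geq\delta/2$. Set $s_k=2^{-k}c_0\delta$ and $B_k=B(x,s_k)$.

\medskip
\noindent\textbf{Step 1: The largest ball.}
Let $\nu=X\rho(x)/|X\rho(x)|$. Follow the field $-\sum\nu_jX_j$ from $x$ for time $s_0/2$, arriving at $x'$. By \eqref{eq-slow}, $\rho$ decreases along this curve at a rate of at least $\delta/4$. Hence $\rho(x')<-c_0\delta^2/16$. Since $|X\rho|\leq2\delta$ on $B_0$, the ball $B(x',s_0/32)\subset B_0$ does not meet $\Omega$. By doubling, $u$ vanishes on a fixed fraction of $B_0$, and \eqref{eq-poincare-zero} gives
\begin{equation}\label{eq-top}
 \fint_{B_0}u^2\leq C\delta^2\fint_{B_0}|Xu|^2.
\end{equation}

\medskip
\noindent\textbf{Step 2: Summation over scales.}
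We compare solutions on consecutive balls, as in Wang's proof of the Schauder estimates \cite{Wang}. Choose $N$ with $c_0\ell/2<s_N\leq c_0\ell$. For $0\leq k\leq N$, let $w_k\in W^{1,2}_{X,0}(B_k\cap\Omega)$ solve $Lw_k=f$ in $B_k\cap\Omega$. By \eqref{eq-friedrichs},
\begin{equation}\label{eq-wk}
 \fint_{B_k}\bigl(w_k^2+s_k^2|Xw_k|^2\bigr)\leq Cs_k^4.
\end{equation}
Write
\[
 u=\sum_{k=0}^Nv_k+w_N,\qquad v_0:=u-w_0,\quad v_k:=w_{k-1}-w_k\quad(k\geq1).
\]
Each $v_k$ belongs to $W^{1,2}_{X,0}(\Omega)$ and satisfies $Lv_k=0$ in $B_k\cap\Omega$. If $y\in B(x,c_2\ell)$, then $B(y,s_k/2)\subset B_k$ and $|X\rho(y)|\geq\delta/4$. So Lemma~\ref{lem-harmonic} applies on $B(y,s_k/2)$. Together with \eqref{eq-top} and \eqref{eq-wk}, it gives
\[
 |X^2v_0(y)|\leq C+\frac C\delta\Bigl(\fint_{B_0}|Xu|^2\Bigr)^{1/2},
 \qquad|X^2v_k(y)|\leq C\quad(1\leq k\leq N).
\]
Since $B_N\subset\Omega$, \eqref{eq-interior} and \eqref{eq-wk} give $\fint_{B(x,c_2\ell)}|X^2w_N|^2\leq C$. As $N\leq C\log(2\delta/\ell)$, we obtain \eqref{eq-local}.

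\medskip
\noindent\textbf{Step 3: Integration.}
Multiply \eqref{eq-local} by $\rho(x)^\epsi$, integrate over $x\in\Omega$, and use Fubini's theorem.

On the left, fix $y\in\Omega$. If $c$ is small, every $x\in B(y,c\ell(y))$ satisfies $y\in B(x,c_2\ell(x))$, $\rho(x)\simeq\rho(y)$, and $\ell(x)\simeq\ell(y)$. By doubling, the left side is at least $C^{-1}\int_\Omega\rho^\epsi|X^2u|^2$.

On the right, the logarithmic term has a bounded integral because $\delta/\ell\leq C/\rho$. In the other term, use $\rho^\epsi\leq\delta^{2\epsi}$. If $y\in B(x,c_0\delta(x))$, then $\delta(x)\simeq\delta(y)$ and $x\in B(y,2c_0\delta(y))$. By doubling, this term contributes at most $C\int_\Omega\delta^{2\epsi-2}|Xu|^2$.
\qed

\section{Estimate with bounded data}\label{sec-bounded}

The main result of this section is the following bound for the energy in a Euclidean boundary layer.

\begin{proposition}\label{prop-layer}
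Let $f\in L^\infty(\Omega)$ and $u=Gf$. For all $s>0$,
\begin{equation}\label{eq-layer}
 \int_{\{0<\rho<s\}}|Xu|^2\,dx\leq C\min\{s,1\}\|f\|_{L^\infty(\Omega)}^2.
\end{equation}
\end{proposition}

Fix $\bar s>0$ such that $\nabla\rho\neq0$ on $\{0\leq\rho\leq\bar s\}$.

\subsection{A volume estimate for lower envelopes}

The next lemma is a variant of the familiar perimeter bound for sets with a uniform exterior ball. We identify functions on $\bT$ with periodic functions on $\bR^n$, and measure volumes in $\bT$.

\begin{lemma}\label{lem-envelope}
Let $t\mapsto\phi_t$ be a continuous map from a compact interval to $C^2(\bT)$. Suppose that, for some $\Gamma\geq1$ and all $t$,
\[
 D^2\phi_t\leq\Gamma I\quad\text{on }\bT,\qquad|\nabla\phi_t|\geq\Gamma^{-1}\quad\text{on }\{0\leq\phi_t\leq\bar s\}.
\]
Then $\psi:=\min_t\phi_t$ satisfies $|\{0<\psi\leq s\}|\leq2n|\bT|\Gamma^3s$ for $0<s\leq\bar s$.
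\end{lemma}

\begin{proof}
Put $h=2\Gamma^2s$. We may assume that $h\Gamma<1$, since otherwise the bound is trivial. On the closed set $Z=\{(x,t):\phi_t(x)=\psi(x)\leq s\}$, define
\[
 T(x,t):=x-h\nabla\phi_t(x).
\]
For $(x,t)\in Z$ and any $x'\in\bR^n$,
\begin{equation}\label{eq-semiconcave}
 \psi(x')\leq\phi_t(x')\leq\psi(x)+\nabla\phi_t(x)\cdot(x'-x)+\tfrac12\Gamma|x'-x|^2.
\end{equation}
Taking $x'=T(x,t)$ gives
\[
 \psi(T(x,t))\leq\psi(x)-\tfrac12h|\nabla\phi_t(x)|^2\leq0.
\]
Indeed, the last inequality is clear if $\psi(x)\leq0$, and otherwise it follows from $|\nabla\phi_t(x)|\geq\Gamma^{-1}$.

Now let $(x',t')\in Z$ as well. Adding \eqref{eq-semiconcave} to the same inequality with the two points exchanged, we find that $(\nabla\phi_t(x)-\nabla\phi_{t'}(x'))\cdot(x-x')\leq\Gamma|x-x'|^2$. Hence
\[
 |T(x,t)-T(x',t')|\geq(1-h\Gamma)|x-x'|.
\]
Thus $T(x,t)\mapsto x$ is a well-defined map from a subset of $\{\psi\leq0\}$ onto $\{\psi\leq s\}$. It commutes with translations by periods and has Lipschitz constant at most $(1-h\Gamma)^{-1}$. Therefore
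\[
 |\{\psi\leq0\}|\geq(1-h\Gamma)^n|\{\psi\leq s\}|\geq|\{\psi\leq s\}|-nh\Gamma|\bT|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop-layer}}

For $s\geq\bar s$, \eqref{eq-layer} is the energy estimate. Let $s<\bar s$ and put $g=f+u$ in $\Omega$. Then $(1+L)u=g$, and $\|g\|_{L^\infty}\leq C\|f\|_{L^\infty}$ by \eqref{eq-G}. We work with the uniformly elliptic operators $L_\eta=L-\eta\Delta$, $0<\eta\leq1$. No constant below depends on $\eta$.

\medskip
\noindent\textbf{Step 1: Trajectories that nearly exit.}
Let $\xi_t(x)$ solve the Stratonovich equation
\[
 d\xi_t=\sum_j\bigl((\operatorname{div}X_j)X_j\bigr)(\xi_t)\,dt+\sqrt2\sum_jX_j(\xi_t)\circ dW^j_t+\sqrt{2\eta}\,d\widetilde W_t,
 \qquad\xi_0=x,
\]
where $W$ and $\widetilde W$ are independent standard Brownian motions, the same for all $x$. The generator is $-L_\eta$. This operator is symmetric and annihilates constants, so Lebesgue measure on $\bT$ is invariant.

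The coefficients are smooth and periodic. By the theory of stochastic flows \cite[Section~4.6]{Kunita}, almost surely the maps $x\mapsto\xi_t(x)$ are smooth diffeomorphisms that depend continuously on $t$ in $C^2$, and
\[
 \sup_{0\leq t\leq1}\,\sup_x\bigl(|D\xi_t(x)|+|D^2\xi_t(x)|+|(D\xi_t(x))^{-1}|\bigr)
\]
has moments of all orders. These moments are controlled by finitely many derivatives of the coefficients, and are therefore bounded uniformly in $\eta$. It follows that the functions $\phi_t=\rho\circ\xi_t$, $0\leq t\leq1$, satisfy the hypotheses of Lemma~\ref{lem-envelope} with a random $\Gamma$ such that $\bE\Gamma^3\leq C$.

For a compact time interval $J$, put $\psi_J(x)=\min_{t\in J}\rho(\xi_t(x))$. If $J=[0,a]$ with $a\leq1$, then Lemma~\ref{lem-envelope} and Fubini's theorem give
\[
 \int_\bT\bP\bigl(0<\psi_J(x)\leq s\bigr)\,dx\leq Cs.
\]
By the Markov property and the invariance of Lebesgue measure, this holds for every interval $J$ of length at most $1$. Divide $[0,t]$ into at most $1+t$ such intervals. The minimum over $[0,t]$ is attained in one of them, so
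\begin{equation}\label{eq-near-exit}
 \int_\bT\bP\bigl(0<\psi_{[0,t]}(x)\leq s\bigr)\,dx\leq C(1+t)s\qquad\text{for all }t>0.
\end{equation}

\medskip
\noindent\textbf{Step 2: Comparison with a smaller domain.}
For $a\in\{0,s\}$, let $u_a^\eta\in H^1_0(\{\rho>a\})$ solve $(1+L_\eta)u_a^\eta=g$ in the smooth open set $\{\rho>a\}$, and extend it by zero. The Feynman--Kac formula reads
\[
 u_a^\eta(x)=\int_0^\infty e^{-t}\,\bE\bigl[g(\xi_t(x));\ \psi_{[0,t]}(x)>a\bigr]\,dt.
\]
By \eqref{eq-near-exit}, the difference $w=u_0^\eta-u_s^\eta$ satisfies $\|w\|_{L^1}\leq Cs\|g\|_{L^\infty}$.

Let $\mathcal E(v,\phi)=\int(Xv\cdot X\phi+\eta\nabla v\cdot\nabla\phi+v\phi)\,dx$. The function $u_s^\eta$ is an admissible test function in both equations, so $\mathcal E(w,u_s^\eta)=0$. By symmetry,
\[
 \mathcal E(w,w)=\mathcal E(u_0^\eta,w)=\int_\Omega gw\,dx\leq Cs\|g\|_{L^\infty}^2.
\]
Since $w=u_0^\eta$ on $\{0<\rho<s\}$, we conclude that
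\begin{equation}\label{eq-layer-eta}
 \int_{\{0<\rho<s\}}|Xu_0^\eta|^2\,dx\leq Cs\|f\|_{L^\infty}^2.
\end{equation}

\medskip
\noindent\textbf{Step 3: Passage to the limit.}
We have $\mathcal E(u_0^\eta,u_0^\eta)\leq\|g\|_{L^2}^2$. Thus $u_0^\eta$ is bounded in $W^{1,2}_{X,0}(\Omega)$, and $\eta\nabla u_0^\eta\to0$ in $L^2$ as $\eta\to0$. Every weak limit solves $(1+L)v=g$ in $\Omega$, and hence equals $u$. Weak lower semicontinuity in \eqref{eq-layer-eta} gives \eqref{eq-layer}.
\qed

\subsection{Proof of Theorem~\ref{thm-main}(1)}

For $0<\epsi\leq1/2$, Proposition~\ref{prop-layer} yields
\[
 \int_\Omega\rho^{\epsi-1}|Xu|^2\,dx
 =(1-\epsi)\int_0^\infty s^{\epsi-2}\int_{\{0<\rho<s\}}|Xu|^2\,dx\,ds
 \leq\frac C\epsi\|f\|_{L^\infty}^2.
\]
Since $\delta^2\geq\rho$, we have $\delta^{2\epsi-2}\leq\rho^{\epsi-1}$. Now \eqref{eq-main-weighted} follows from Proposition~\ref{prop-whitney}.
\qed

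\section{Estimate near the endpoint $L^1$}\label{sec-L1}

At the other end of the scale, the shape of the boundary plays no role. We use the classical observation that extending a solution by zero creates a boundary measure whose mass is controlled by the source; compare \cite{BP} for the Laplacian.

\begin{proposition}\label{prop-L1}
Let $0<\epsi<1$ and $1<q_0<\infty$. If $f\in L^\infty(\Omega)$ and $u=Gf$, then
\[
 \|Xu\|_{L^1(\Omega)}+\|\rho^\epsi X^2u\|_{L^1(\Omega)}\leq C(\epsi,q_0)\|f\|_{L^{q_0}(\Omega)}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq-G}, it suffices to bound the left side by $C\|g\|_{L^{q_0}}$ whenever $g$ is bounded and $u\in W^{1,2}_{X,0}(\Omega)$ solves $(1+L)u=g$. By linearity we may assume that $g\geq0$, so that $u\geq0$. Extend $g$ by zero.

Let $0\leq\phi\in C^\infty(\bT)$ and $\tau>0$. Test the equation with $\phi\min\{u/\tau,1\}$ and drop the nonnegative term containing $|Xu|^2$. This gives
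\[
 \int\min\{u/\tau,1\}\,(Xu\cdot X\phi+u\phi)\,dx\leq\int g\phi\,dx.
\]
Let $\tau\to0$, recalling that $Xu=0$ almost everywhere on $\{u=0\}$. We see that the distribution $\mu:=g-(1+L)u$ on $\bT$ is nonnegative. It is thus a measure, supported on $\p\Omega$, and
\[
 \mu(\bT)=\int(g-u)\,dx\leq\|g\|_{L^1}.
\]

The resolvent $\mathcal R=(1+L)^{-1}$ on $\bT$ is symmetric and, by hypoellipticity, preserves $C^\infty(\bT)$. Hence $u=\mathcal Rg-\mathcal R\mu$, where
\[
 \mathcal R\mu(x)=\int_0^\infty e^{-t}\int_{\p\Omega}h_t(x,y)\,d\mu(y)\,dt.
\]
Since $\mathcal R$ is a contraction on $L^{q_0}$, (F3) gives $\|\mathcal Rg\|_{W^{2,q_0}_X(\bT)}\leq C\|g\|_{L^{q_0}}$.

It remains to estimate $\mathcal R\mu$. For $0\leq a\leq1$ and $|I|\leq2$,
\[
 \int_\bT d(x,y)^a|X_x^Ih_t(x,y)|\,dx\leq C\min\{t,1\}^{(a-|I|)/2}.
\]
For $t\leq1$ this follows from (F4) and doubling, and for $t>1$ from the semigroup property. Moreover, $\rho(x)\leq Cd(x,y)$ for $x\in\Omega$ and $y\in\p\Omega$. Taking $a=0$ when $|I|=1$ and $a=\epsi$ when $|I|=2$, we obtain
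\[
 \int_\Omega\bigl(|X\mathcal R\mu|+\rho^\epsi|X^2\mathcal R\mu|\bigr)\,dx
 \leq C\mu(\bT)\int_0^\infty e^{-t}\min\{t,1\}^{\epsi/2-1}\,dt\leq\frac C\epsi\|g\|_{L^1}.
\]
The absolute convergence also justifies the differentiation under the integral sign in $\Omega$.
\end{proof}

\section{Interpolation and estimates with $L^q$ data}\label{sec-interpolation}

\subsection{Proof of Theorem~\ref{thm-main}(2)}

Since $\Omega$ is bounded, it is enough to treat $q<\infty$. The assumption on $p$ says that $1/p>1/2+1/(2q)$. Choose $q_0\in(1,q)$ so close to $1$ that
\[
 \frac1{p_1}:=\frac12+\frac{q_0}{2q}<\frac1p,
\]
and then choose $0<\epsi<\min\{1/4,\,1/p-1/p_1\}$. Consider the linear operator
\[
 Sf:=\bigl(XGf,\ \rho^\epsi X^2Gf\bigr),\qquad f\in L^\infty(\Omega).
\]
Proposition~\ref{prop-L1} gives $\|Sf\|_{L^1}\leq C\|f\|_{L^{q_0}}$. Part (1), with $2\epsi$ in place of $\epsi$, gives $\|Sf\|_{L^2}\leq C\|f\|_{L^\infty}$. The Riesz--Thorin theorem, with weight $q_0/q$ on the first estimate, yields
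\[
 \|Sf\|_{L^{p_1}(\Omega)}\leq C\|f\|_{L^q(\Omega)}.
\]
Let $1/b=1/p-1/p_1$. Since $\epsi b<1$, we have $\rho^{-\epsi}\in L^b(\Omega)$, and H\"older's inequality gives
\[
 \|X^2Gf\|_{L^p(\Omega)}\leq\|\rho^{-\epsi}\|_{L^b(\Omega)}\|\rho^\epsi X^2Gf\|_{L^{p_1}(\Omega)}\leq C\|f\|_{L^q(\Omega)}.
\]
Together with \eqref{eq-G}, this proves \eqref{eq-main} for bounded $f$. For such $f$, we also have $Gf\in W^{1,2}_{X,0}(\Omega)\subset W^{1,p}_{X,0}(\Omega)$. The general case follows by density.
\qed

\subsection{Inhomogeneous boundary data}

We prove Corollary~\ref{cor-data}. Since $u=\varphi+G(f-L\varphi)$, we may assume that $\varphi=0$. The bound for $X^2u$ is then contained in Theorem~\ref{thm-main}. For the gradient, we use the Gagliardo--Nirenberg argument.

Fix $1<p<2$. For $\tau>0$, put
\[
 b_\tau:=\frac{|Xu|}{(1+\tau|Xu|^2)^{1/2}},\qquad V:=b_\tau^{2p-2}Xu.
\]
Then $V\in L^2(\Omega)$, and the chain rule gives $|XV|\leq Cb_\tau^{2p-2}|X^2u|\in L^1(\Omega)$. The bounded function $u$ is a limit, in $W^{1,2}_X$ and almost everywhere, of uniformly bounded functions in $C_c^\infty(\Omega)$. We may therefore integrate by parts:
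\[
 \int_\Omega b_\tau^{2p}\leq\int_\Omega V\cdot Xu=\int_\Omega u\sum_jX_j^*V_j
 \leq C\|u\|_{L^\infty}\|b_\tau\|_{L^{2p}}^{2p-2}\|u\|_{W^{2,p}_X(\Omega)}.
\]
Dividing and letting $\tau\to0$, we get
\[
 \|Xu\|_{L^{2p}(\Omega)}^2\leq C\|u\|_{L^\infty(\Omega)}\|u\|_{W^{2,p}_X(\Omega)}\leq C\|f\|_{L^\infty(\Omega)}^2.
\]
Since $2p$ can be taken arbitrarily close to $4$, the corollary follows.
\qed

\section{Examples on Carnot groups}\label{sec-examples}

In the examples, the complement of $\Omega$ meets certain horizontal planes in very small discs. A small disc has only logarithmically small capacity in the plane, so the solution must rise steeply next to it.

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Use coordinates $(x,y,z)\in\bR^2\times\bR^{r-1}\times\bR$, and set
\[
 X_1=\p_{x_1},\qquad X_2=\p_{x_2},\qquad X_3=\sum_{k=1}^{r-1}x_1^{k-1}\p_{y_k}+x_1^{r-1}\p_z.
\]
These fields generate a Carnot group of step $r$, namely the product of $\bR$ and the model filiform group. They are divergence free, so $L=-\Delta_x-X_3^2$. Let $\Omega$ be any bounded $C^\infty$ domain that coincides with $\{z<|x|^2\}$ in the Euclidean ball of radius $2$ about the origin.

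\medskip
\noindent\textbf{Step 1: A lower barrier.}
For small $R>0$, let $\tau=R^{r/2}$. Since $r\geq3$, we may assume that $2\tau<R$. Define
\[
 \phi(y,z):=1-|y|^2-R^{-2r}z^2,\qquad D:=\{\tau<|x|<R,\ \phi>0\}.
\]
On $D$ we have $z<R^r<|x|^2$, so $D\subset\Omega$. Let $f$ be the indicator function of $D$ and let $u=Gf\geq0$. Then
\begin{equation}\label{eq-f-norm}
 \|f\|_{L^q(\Omega)}\leq CR^{(r+2)/q}.
\end{equation}
On $\overline D$, consider
\[
 w:=\frac{A(x)\phi(y,z)}{4+2r},\qquad A(x):=R^2\frac{\log(|x|/\tau)}{\log(R/\tau)}-|x|^2.
\]
We have $w\leq0$ on $\p D$. In $D$, we have $-\Delta_xA=4$, $X_3A=0$, $|A|\leq R^2$, and
\[
 |X_3^2\phi|=2\sum_{k=1}^{r-1}x_1^{2k-2}+2R^{-2r}x_1^{2r-2}\leq2rR^{-2}.
\]
Thus $Lw\leq1=Lu$ in $D$. For $\sigma>0$, the function $(w-u-\sigma)_+$ has compact support in $D$. Testing with it and letting $\sigma\to0$, we find that $u\geq w$ in $D$.

Let
\[
 P:=\{(y,z):|y|<1/2,\ R^r/4<z<R^r/2\},\qquad|P|\simeq R^r.
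\]
On $P$ we have $\phi\geq1/2$. Hence, for small $R$,
\begin{equation}\label{eq-lower}
 u(x,y,z)\geq\frac{cR^2}{|\log R|}\qquad\text{if }|x|=2\tau\text{ and }(y,z)\in P.
\end{equation}

\medskip
\noindent\textbf{Step 2: Integration over slices.}
For $(y,z)\in P$, let $U_z=\{x:\sqrt z<|x|<2\tau\}$. For almost every such $(y,z)$, the function $u(\cdot,y,z)$ belongs to $W^{2,1}(U_z)$ by Theorem~\ref{thm-main}. Its trace on $|x|=\sqrt z$ is zero, because the zero extension of $u$ has $\nabla_xu\in L^2$. Let $M(s)$ be its mean over the circle $|x|=s$.

In polar coordinates $(s,\vartheta)$, with $e$ the unit angular vector, $D_x^2u(e,e)=s^{-1}u_s+s^{-2}u_{\vartheta\vartheta}$. Therefore, by \eqref{eq-lower},
\[
 \int_{U_z}D_x^2u(e,e)\,dx=\int_{U_z}\frac{u_s}{|x|}\,dx=2\pi\bigl(M(2\tau)-M(\sqrt z)\bigr)\geq\frac{cR^2}{|\log R|}.
\]
Let $E=\{(x,y,z):(y,z)\in P,\ x\in U_z\}\subset\Omega$. Integrating over $P$, and using $|x|\geq\tau/2$ on $E$, we get
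\[
 \int_E|X^2u|\geq\frac{cR^{r+2}}{|\log R|},\qquad\int_E|Xu|\geq\frac{c\,\tau R^{r+2}}{|\log R|}.
\]
Since $|E|\leq CR^{2r}$, H\"older's inequality gives
\[
 \|X^2u\|_{L^p(\Omega)}\geq\frac{cR^{2-r+2r/p}}{|\log R|},\qquad
 \|Xu\|_{L^\beta(\Omega)}\geq\frac{cR^{2-r/2+2r/\beta}}{|\log R|}.
\]
Compare these bounds with \eqref{eq-f-norm} and let $R\to0$. The estimate in (1) forces $2-r+2r/p\geq(r+2)/q$, which is \eqref{eq-necessary}. The estimate in (2) forces $2-r/2+2r/\beta\geq0$, that is, $1/\beta\geq1/4-1/r$.
\end{proof}

\subsection*{Discussion of the remaining cases}

For bounded data, the choice $\epsi=1/|\log s|$ in \eqref{eq-main-weighted} gives
\[
 \int_{\{\rho>s\}}|X^2u|^2\,dx\leq C|\log s|\,\|f\|_{L^\infty(\Omega)}^2,\qquad0<s<e^{-2}.
\]
We do not know whether the logarithm can always be removed. Also, for a fixed step $r$, there is a gap of order $1/r$ between the condition on $1/p$ in Theorem~\ref{thm-main} and the necessary condition \eqref{eq-necessary}. The exact range for each fixed $r$ is not determined here.

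\end{document}
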